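# Wave operators on $\mathbb Z^d$, $d\ge2$, are unbounded on $\ell^p$ for every $p\neq2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The wave operators of $-\Delta+V$ are known to be $L^p$-bounded for $1<p<\infty$ on $\mathbb R^d$ and on $\mathbb Z$, under standard assumptions on $V$. We settle the corresponding question on $\mathbb Z^d$ for all $d\ge2$, in the negative. For every nonzero real $V\in\ell^1(\mathbb Z^d)$, the wave operators are unbounded on $\ell^p$ for every $p\ne2$. No spectral assumption is needed. We also show that for $d\geq3$ the dispersive estimate with the free rate $t^{-d/3}$ still holds, under the usual spectral assumption.

## 1. Introduction

On $\ell^2(\mathbb Z^d)$ let
$$H_0f(x)=-\tfrac12\sum_{|y-x|=1}f(y),\qquad H=H_0+V,$$
with $V$ real and bounded. The discrete Laplacian satisfies $-\Delta=2(H_0+d)$, so this normalisation loses nothing. Write $\hat f(k)=(2\pi)^{-d/2}\sum_x f(x)e^{-ik\cdot x}$, and let $m(D)$ be the Fourier multiplier with symbol $m$. Then
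$$H_0=\omega(D),\qquad \omega(k)=-\sum_{j=1}^d\cos k_j .$$
The wave operators and the scattering operator are
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad S=W_+^*W_- .$$
We call an operator $T$ *$\ell^p$-bounded* if $\|Tf\|_p\le C\|f\|_p$ for all finitely supported $f$. The problem is to determine when $W_\pm$ are $\ell^p$-bounded. Such bounds transfer estimates from $H_0$ to $H$ through the identity $F(H)P_{ac}(H)=W_\pm F(H_0)W_\pm^*$.

### Previous results

On $\mathbb R^d$, boundedness for $1<p<\infty$ under suitable regularity, decay and threshold assumptions is due to Yajima [Y1, Y2] for $d\ge2$; see Weder [We] for $d=1$. Recent work addresses the endpoints [CMY]. Known causes of failure are threshold singularities, rough potentials in high dimensions [EGG], and long-range effects: Hoshiya and Taira [HT] prove unboundedness for $p\neq 2$ of *modified* wave operators.

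On $\mathbb Z$, Cuccagna [C] proved boundedness for $1<p<\infty$ under a moment condition on $V$. Huang and Yao [HY] proved the analogue for $\Delta^2+V$ on $\mathbb Z$. They describe the lattice problem as largely unexplored, with [C] the only earlier result.

For $\mathbb Z^d$ with $d\geq2$, I know of no previous result in either direction. Chen, Huang and Yao [CHY] recently obtained resolvent expansions at all thresholds on $\mathbb Z^3$, with dispersive estimates and wave operator bounds among their motivations. They deduced time decay between weighted $\ell^2$ spaces. The unweighted $\ell^1\to\ell^\infty$ decay $t^{-d/3}$ is known, and sharp, for $V=0$ [SK]. It is also known with decaying potentials when $d=1$; see [EKT] and its references.

### New results

**Theorem 1.** *Let $d\ge2$, let $V\in\ell^1(\mathbb Z^d)$ be real and not identically zero, and let $p\in[1,\infty]\setminus\{2\}$. Then none of $W_+,W_-,W_+^*,W_-^*$ is $\ell^p$-bounded.*

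This applies even to an arbitrarily small potential at a single site. The obstruction is that boundedness would force scattering to conserve a second quantity besides the energy, namely
$$\kappa(k)=\sum_{j=1}^d\frac{\sin^2k_j}{\cos k_j}.$$

**Theorem 2.** *Let $d\ge 2$, and let $V$ be any bounded real potential for which $W_\pm$ exist and have the same range. Suppose that $W_-$ is $\ell^p$-bounded for some $p\neq2$. Then:*

1. *$S$ commutes with every bounded Borel function of $\kappa(D)$.*
2. *If $V\in\ell^1$, or if $|V(x)|\le C(1+|x|)^{-1-\varepsilon}$ for some $\varepsilon>0$, then $S=I$.*

The main application of wave operator bounds nevertheless survives. Put
$$u=|V|^{1/2},\qquad w=u\operatorname{sgn}V,\qquad R_0(z)=(H_0-z)^{-1},\qquad A(z)=uR_0(z)w .$$

**Theorem 3.** *Let $d\ge3$ and let $V\in\ell^1(\mathbb Z^d)$ be real. Suppose that $I+A(\lambda+i0)$ is invertible for every $\lambda\in[-d,d]$. Then*
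$$\|e^{-itH}P_{ac}(H)\|_{\ell^1\to\ell^\infty}\le C(1+|t|)^{-d/3}.$$

The boundary values exist by Section 2. The hypothesis is the usual exclusion of eigenvalues and resonances from $[-d,d]$, and it holds whenever $\|V\|_1$ is small. We do not treat the dispersive estimate for $d=2$.

### The idea and its sources

Michta and Slade [MS] study the lattice Green function below the spectrum, with mass parameter $a$. They write it as a single integral of a product of modified Bessel functions. The asymptotics are governed by the saddle point $\upsilon$ that solves
$$\sum_j\sqrt{1+x_j^2\upsilon^2}=d(1+a^2),$$
and by the second derivative of the exponent there, which is proportional to $\sum_jx_j^2\upsilon^2/\sqrt{1+x_j^2\upsilon^2}$. They find an anisotropic geometry whose *shape changes with the spectral parameter*.

We use this idea inside the spectrum. With $\upsilon=i/t$, the saddle equation becomes
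$$-\sum_j\epsilon_j\sqrt{1-x_j^2/t^2}=E,\qquad\epsilon_j=\pm1, \tag{1}$$
and the second sum becomes $-\kappa(k)$, where $\sin k_j=x_j/t$. Equation (1) describes the front at time $t$ of a wave of energy $E$.

On $\mathbb R^d$ all such fronts are concentric spheres. On $\mathbb Z^d$ their shape depends on $E$, so they form a two-parameter family. By emitting different energies at different times, we can make the fronts pile up in one region, as in a Besicovitch set, while they stay essentially disjoint in another. This is incompatible with $\ell^p$-boundedness if scattering connects the two regions.

Playing such a configuration against a square function inequality is Fefferman's idea [F]. Lemma 8 is a variant of the constructions of Sawyer [Sa] and Keich [Ke]. Theorem 3 uses the Wiener algebra method of Beceanu and Goldberg [BG]. Bessel estimates and trace formulas were used earlier in lattice scattering in [KM] and [IK], respectively.

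### Quoted facts

Besides textbook analysis, we use the following results. Here $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{\rm tr}$ are the Hilbert–Schmidt and trace norms.

**(F1)** (Kato–Rosenblum and Birman–Krein; see [Ya, Chapters 6–8].) Let $V\in\ell^1$, so that $V$ is trace class. Then $W_\pm$ exist and have the same range. The operator $S$ is a direct integral of unitaries $S(E)$ on $L^2(M_E,d\sigma/|\nabla\omega|)$, where $M_E=\{\omega=E\}$. For almost every $E\in[-d,d]$, the operator $S(E)-I$ is trace class and
$$\det S(E)=\frac{\Phi(E-i0)}{\Phi(E+i0)},\qquad \Phi(z)=\det(I+VR_0(z))=\det(I+A(z)).$$
The function $\Phi$ is holomorphic off $[-d,d]$, tends to $1$ at infinity, has only real zeros, and satisfies $\Phi(\bar z)=\overline{\Phi(z)}$.

**(F2)** ([Si, Chapter 9].) The regularised determinant $\det_2(I+A)=e^{-\operatorname{tr}A}\det(I+A)$ extends continuously to Hilbert–Schmidt operators, and $|\det_2(I+A)|\le\exp(\frac12\|A\|_{\rm HS}^2)$.

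**(F3)** (Classical; a proof is in [YZ, Lemma 4.1].) Uniformly in $n\in\mathbb Z$ and $t\ge1$,
$$|J_n(t)|\lesssim t^{-1/2}+t^{-1/3}\bigl(1+t^{-1/3}\bigl|t-|n|\bigr|\bigr)^{-1/4}.$$

## 2. The Bessel representation

The convolution kernels of $e^{-itH_0}$ and, for $\operatorname{Im}z>0$, of $R_0(z)$ are
$$K(t,x)=\prod_{j=1}^d i^{x_j}J_{x_j}(t),\qquad G_z(x)=i\int_0^\infty e^{izt}K(t,x)\,dt. \tag{2}$$
By (F3) and $|J_n|\le1$, we have $|K(t,x)|\lesssim(1+|t|)^{-d/3}$.

**Lemma 4.** *Let $d\ge3$. For every nonnegative $\mu\in\ell^1(\mathbb Z^d)$,*
$$\int_0^\infty\Bigl(\sum_x\mu(x)|K(t,x)|^2\Bigr)^{1/2}dt\le C_d\|\mu\|_1^{1/2}.$$
*In particular, $G_z(x)$ is bounded uniformly in $x$ and $z$, and extends continuously to $\operatorname{Im}z\ge0$.*

*Proof.* For $T\ge1$, (F3) gives $\int_T^{2T}|J_n|^6dt\lesssim T^{-5/3}$. Apply Hölder's inequality to three factors in (2) and bound the others by $1$. This gives $\int_T^{2T}|K(t,x)|^2dt\lesssim T^{-5/3}$ uniformly in $x$.

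By Cauchy–Schwarz, the interval $[T,2T]$ contributes at most $CT^{-1/3}\|\mu\|_1^{1/2}$. Sum over dyadic $T$, and use $|K|\le1$ on $[0,1]$. For the last assertion take $\mu=\delta_x$. ∎

**Lemma 5.** *Let $d=2$ and $\mathcal T=\{-2,0,2\}$.*

1. *$G_z(x)$ extends continuously to $\{\operatorname{Im}z\ge0\}\setminus\mathcal T$, and $\sup_x|G_z(x)|\lesssim\log(2+1/\operatorname{dist}(z,\mathcal T))$.*
2. *$\operatorname{Re}G_{iy}(x)$ is bounded uniformly in $x$ and $y>0$.*

*Proof.* (1) Integrating the Fourier representation in $k_2$ gives
$$G_z(x)=-\frac1\pi\int_0^\pi\cos(k_1x_1)\frac{q^{|x_2|}}{\sqrt{\zeta^2-1}}\,dk_1,\qquad \zeta=z+\cos k_1,\quad q=\sqrt{\zeta^2-1}-\zeta,$$
with the branch for which $|q|\le1$. In the variable $c=\cos k_1$, the integrand is bounded by a constant times
$$\sum_{\sigma,\sigma'=\pm1}|c-\sigma|^{-1/2}\,|c+z-\sigma'|^{-1/2}.$$
For complex $\eta\ne0$, splitting at $|s|=2|\eta|$ shows that
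$$\int_{-2}^2|s|^{-1/2}|s+\eta|^{-1/2}ds\lesssim\log(2+1/|\eta|).$$
This gives the stated bound. When $z$ stays away from $\mathcal T$, the two singularities in each term are separated. The integrands are then bounded in $L^{3/2}(dc)$, and continuity follows from Vitali's theorem.

(2) By symmetry take $x_1,x_2\ge0$. Put $n=x_1+x_2$ and $m=x_1-x_2$. By (2), $G_{iy}(x)$ is purely imaginary if $n$ is even. For odd $n$ we use the classical formulas [Wa, §§5.43, 13.2]
$$J_{x_1}(t)J_{x_2}(t)=\frac2\pi\int_0^{\pi/2}J_n(2t\cos\theta)\cos m\theta\,d\theta,\qquad \int_0^\infty e^{-yt}J_n(ct)\,dt=\frac{\phi(c)}c,$$
where
$$\phi(c)=\frac{c}{\sqrt{y^2+c^2}}\Bigl(\frac c{y+\sqrt{y^2+c^2}}\Bigr)^n .$$
Since $m$ is odd, the substitution $\theta=\pi/2-\alpha$ gives
$$G_{iy}(x)=\pm\frac1\pi\int_0^{\pi/2}\phi(2\sin\alpha)\frac{\sin m\alpha}{\sin\alpha}\,d\alpha .$$
The function $\phi$ is increasing, with values in $[0,1]$. The integrals of the Dirichlet kernel $\sin m\alpha/\sin\alpha$ over subintervals of $[0,\pi/2]$ are uniformly bounded. The second mean value theorem finishes the proof. ∎

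For $V\in\ell^1$, the kernel of $A(z)$ is $u(x)G_z(x-y)w(y)$. Hence
$$\|A(z)\|_{\rm HS}\le\|V\|_1\|G_z\|_\infty,\qquad \operatorname{tr}A(z)=G_z(0)\sum_xV(x). \tag{3}$$
By dominated convergence, $A(z)$ is Hilbert–Schmidt continuous up to the real axis, with $\mathcal T$ excluded when $d=2$. By (F2), $\Phi$ is continuous up to the same set.

## 3. The large-time limit of an $\ell^p$ bound

In Sections 3–5 we assume the hypotheses of Theorem 2. Interpolating with $\ell^2$, we may assume that $1<p<\infty$. By truncation and Fatou's lemma, the bound $\|W_-f\|_p\le C\|f\|_p$ holds for all $f\in\ell^1$.

A *cell* is one of the $2^d$ sets $Q=\{k\in\mathbb T^d:\epsilon_j\cos k_j>0\text{ for all }j\}$. The velocity map $\nabla\omega(k)=(\sin k_j)_j$ is a diffeomorphism from $Q$ onto $(-1,1)^d$. Let $k_Q$ be its inverse. If $\hat f$ vanishes outside $Q$, define
$$\mathcal V_Qf(v)=\hat f(k_Q(v))\prod_j(1-v_j^2)^{-1/4}$$
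on $(-1,1)^d$, and extend it by zero to $\mathbb R^d$. Then $\|\mathcal V_Qf\|_{L^2}=\|f\|_2$.

**Lemma 6.** *Let $f\in\ell^2$ with $\hat f=0$ outside $Q$, and let $\tau>0$. As $R\to\infty$,*
$$R^{d/2}\bigl|(e^{-iR\tau H_0}f)(\lfloor Ry\rfloor)\bigr|\longrightarrow\tau^{-d/2}|\mathcal V_Qf(y/\tau)|\quad\text{in }L^2(\mathbb R^d,dy).$$
*If $\hat f\in C_c^\infty(Q)$, the convergence also holds in $L^p$.*

*Proof.* Let $\hat f\in C_c^\infty(Q)$. The Hessian of $\omega$ is $\operatorname{diag}(\cos k_j)$, which is nondegenerate on $Q$. Stationary phase gives
$$t^{d/2}|(e^{-itH_0}f)(x)|=|\mathcal V_Qf(x/t)|+O(1/t)$$
uniformly in $x$. For $|x|\ge2\sqrt d\,t$, integration by parts gives $|(e^{-itH_0}f)(x)|\le C_N|x|^{-N}$. So the functions in the lemma converge pointwise and are dominated by $C_N(1+|y|)^{-N}$. This proves both claims for smooth $\hat f$.

Replacing $f$ by $f'$ changes either side by at most $\|f-f'\|_2$ in $L^2$. The general case therefore follows by density. ∎

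**Lemma 7.** *Let $Q,\tilde Q$ be cells, let $\chi\in C_c^\infty(\tilde Q)$, and put $T=\chi(D)S$. There is a constant $C$ such that*
$$\Bigl\|\Bigl(\sum_m\tau_m^{-d}\,|\mathcal V_{\tilde Q}Tf_m(\cdot/\tau_m)|^2\Bigr)^{1/2}\Bigr\|_{L^p}\le C\,\Bigl\|\Bigl(\sum_m\tau_m^{-d}\,|\mathcal V_Qf_m(\cdot/\tau_m)|^2\Bigr)^{1/2}\Bigr\|_{L^p} \tag{4}$$
*for every finite family of numbers $\tau_m>0$ and of functions $f_m$ with $\hat f_m$ bounded and compactly supported in $Q$.*

*Proof.* Since the ranges of $W_\pm$ agree, $W_-=W_+S$. Hence $W_-e^{-itH_0}f=e^{-itH}W_+Sf$. By the definition of $W_+$, the operator $L=\chi(D)W_-$ therefore satisfies
$$\|Le^{-itH_0}f-e^{-itH_0}Tf\|_2\to0\qquad(t\to+\infty). \tag{5}$$
The kernel of $\chi(D)$ is summable, so $L$ is $\ell^p$-bounded. Khintchine's inequality gives
$$\Bigl\|\Bigl(\sum_m|L\psi_m|^2\Bigr)^{1/2}\Bigr\|_p\le C\Bigl\|\Bigl(\sum_m|\psi_m|^2\Bigr)^{1/2}\Bigr\|_p$$
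for $\psi_m\in\ell^1$, with $C$ independent of the number of terms.

First let $\hat f_m\in C_c^\infty(Q)$. Take $\psi_m=e^{-iR\tau_mH_0}f_m$, multiply both sides by $R^{d/2-d/p}$, and write the sums over $x$ as integrals over $y$ with $x=\lfloor Ry\rfloor$. By Lemma 6, the right side converges to the right side of (4). By (5) and Lemma 6, the square function on the left converges in $L^2$ to the one in (4). It thus converges almost everywhere along a subsequence, and Fatou's lemma gives (4).

In general, approximate each $\mathcal V_Qf_m$ in $L^2\cap L^p$ by functions in $C_c^\infty((-1,1)^d)$. Since $T$ is bounded on $\ell^2$, Fatou's lemma applies again. ∎

## 4. A Besicovitch lemma

**Lemma 8.** *Let $\mathcal I$ be a bounded half-open interval, let $Z_1,Z_2$ be disjoint compact intervals, and let $M>0$. There is a constant $C_0$ with the following property. For each integer $n\ge2$ there are a partition of $\mathcal I$ into finitely many intervals $I_m$, and numbers $s_m$ with $|s_m|\le C_0$, such that:*

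*(a) If $a\in C^2(\mathcal I)$, $a'(\mathcal I)\subset Z_1$ and $|a''|\le M$, then $\bigcup_m(s_m+a(I_m))$ has measure at most $C_0/n$.*

*(b) If $b\in C^1(\mathcal I)$ and $b'(\mathcal I)\subset Z_2$, then each real number lies in at most $C_0$ of the sets $s_m+b(I_m)$.*

*Proof.* After an affine change of variable, $\mathcal I=[0,1)$. Changing the signs of $a,b,s_m$ if necessary, we may assume that $Z_1=[\alpha,\beta]$ and $\gamma:=\min Z_2-\beta>0$. Put
$$\delta=\frac{\beta-\alpha}n,\qquad\lambda_j=\alpha+j\delta,\qquad h_j=n^{-j},\qquad s(E)=-\alpha E-\delta\sum_{i=1}^nh_i\{E/h_i\},$$
where braces denote the fractional part. For every $1\le j\le n$,
$$s(E)=-\lambda_jE+\delta\sum_{i\le j}h_i\lfloor E/h_i\rfloor-\delta\sum_{j<i\le n}h_i\{E/h_i\}. \tag{6}$$
Let $h=h_{n+1}$, $I_m=[mh,(m+1)h)$ and $s_m=s(mh)$, for $0\le m<1/h$. Then $|s_m|\le|\alpha|+\beta-\alpha$. On $I_m$ the function $s$ is affine with slope $-\beta$, so $|s-s_m|\le|\beta|h$ there.

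(a) Divide $[0,1)$ into $n$ intervals of length $h_1$. On each of them $a'$ varies by at most $M/n$. So there is an index $j\in\{1,\dots,n\}$ with $|a'-\lambda_j|\le M/n+\delta$ throughout that interval. Subdivide it into half-open intervals $L$ of length $h_j$. On each such $L$:

- the first sum in (6) is constant;
- the last term of (6) has modulus at most $\delta h_j$;
- $a(E)-\lambda_jE$ oscillates by at most $(M/n+\delta)h_j$.

Also $h\le h_j/n$. Hence $\bigcup_{I_m\subset L}(s_m+a(I_m))$ lies in an interval of length at most $C|L|/n$. Summing over all $L$ proves (a).

(b) By (6) with $j=n$, the function $s(E)+\beta E$ is nondecreasing. So the points $c_m=s_m+b(mh)$ satisfy $c_{m+1}-c_m\ge\gamma h$. The set $s_m+b(I_m)$ lies within $Bh$ of $c_m$, where $B=\max_{z\in Z_2}|z|$. The overlap is therefore at most $1+2B/\gamma$. ∎

## 5. Proof of Theorem 2

### 5.1 The conservation law

The function $\kappa$ is real analytic and nonconstant on each cell, so its level sets are null. In particular,
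$$\Omega=\Bigl\{k:\prod_j\cos k_j\ne0,\ \kappa(k)\ne0\Bigr\}$$
is open and has full measure.

**Claim.** *If $k_0,\tilde k_0\in\Omega$ and $\kappa(k_0)\ne\kappa(\tilde k_0)$, then these points have neighbourhoods $U,\tilde U$ with $1_{\tilde U}(D)\,S\,1_U(D)=0$.*

If $\omega(k_0)\neq\omega(\tilde k_0)$, this holds because $S$ commutes with $H_0$. So suppose that both energies equal $E_0$. Let $Q,\tilde Q$ be the cells containing the two points.

**Geometry of the fronts.** In terms of velocity, the energy on $Q$ is
$$E_Q(v)=\omega(k_Q(v))=-\sum_j\epsilon_j\sqrt{1-v_j^2},$$
as in (1). Its radial derivative is
$$v\cdot\nabla E_Q(v)=\sum_j\frac{\epsilon_jv_j^2}{\sqrt{1-v_j^2}}=\kappa(k_Q(v)).$$
This is nonzero at $v_0=\nabla\omega(k_0)$, and in particular $v_0\ne0$. By the implicit function theorem, direction and energy are smooth coordinates near $v_0$:
$$v=e^{\rho_\theta(E)}\theta,\qquad E_Q(v)=E,\qquad \rho_\theta'(E)=\frac1{\kappa(k_Q(v))}.$$
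Here $\theta$ ranges over an open set $\Theta\subset\mathbb S^{d-1}$. Define $\tilde\rho_\theta$ and $\tilde\Theta$ in the same way at $\tilde k_0$.

Shrink $\Theta$ and $\tilde\Theta$, and choose a small half-open interval $\mathcal I$ with $E_0$ in its interior. We can arrange that $\rho_\theta,\tilde\rho_\theta$ and their second derivatives are uniformly bounded on $\mathcal I$. Since $\kappa(k_0)\ne\kappa(\tilde k_0)$, we can also arrange that
$$\rho_\theta'(\mathcal I)\subset Z\quad(\theta\in\Theta),\qquad\tilde\rho_\theta'(\mathcal I)\subset\tilde Z\quad(\theta\in\tilde\Theta)$$
for two *disjoint* compact intervals $Z,\tilde Z$. Let $U\subset Q$ and $\tilde U\subset\tilde Q$ correspond to $\Theta\times\operatorname{int}\mathcal I$ and $\tilde\Theta\times\operatorname{int}\mathcal I$.

**Test functions.** Fix $\hat f\in C_c^\infty(U)$ and $\chi\in C_c^\infty(\tilde U)$. Put $T=\chi(D)S$, $g=\mathcal V_Qf$ and $\tilde g=\mathcal V_{\tilde Q}Tf$. It suffices to show that $\tilde g=0$.

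Take $I_m,s_m$ from Lemma 8, with $(Z_1,Z_2)$ equal to $(\tilde Z,Z)$ or $(Z,\tilde Z)$ as specified below. Put $\tau_m=e^{s_m}$ and
$$g_m(y)=\tau_m^{-d/2}\bigl(1_{I_m}(E_Q)\,g\bigr)(y/\tau_m),\qquad F=\Bigl(\sum_m|g_m|^2\Bigr)^{1/2}.$$
Define $\tilde g_m$ and $\tilde F$ in the same way from $\tilde g$ and $E_{\tilde Q}$. In what follows, implicit constants do not depend on $n$.

Apply Lemma 7 to $f_m=1_{I_m}(H_0)f$. Since $T$ commutes with $1_{I_m}(H_0)$, we obtain
$$\|\tilde F\|_{L^p}\lesssim\|F\|_{L^p}. \tag{7}$$
The $\tau_m$ are bounded above and below, so
$$\|F\|_{L^2}=\|g\|_{L^2},\qquad\sum_m\|g_m\|_{L^p}^p\asymp\|g\|_{L^p}^p.$$
The function $g_m$ vanishes outside
$$\Gamma_m=\{e^r\theta:\ \theta\in\Theta,\ r\in s_m+\rho_\theta(I_m)\}.$$
The same statements hold with tildes. All the sets $\Gamma_m$ and $\tilde\Gamma_m$ lie in a fixed ball.

**Case $p>2$.** Take $(Z_1,Z_2)=(\tilde Z,Z)$. By Lemma 8(a) and polar coordinates, $|\bigcup_m\tilde\Gamma_m|\lesssim1/n$. By Lemma 8(b), the $\Gamma_m$ have bounded overlap, so $\|F\|_{L^p}\asymp\|g\|_{L^p}$. Hölder's inequality and (7) give
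$$\|\tilde g\|_{L^2}=\|\tilde F\|_{L^2}\lesssim n^{-(\frac12-\frac1p)}\|\tilde F\|_{L^p}\lesssim n^{-(\frac12-\frac1p)}\|g\|_{L^p}.$$

**Case $p<2$.** Take $(Z_1,Z_2)=(Z,\tilde Z)$. Now $|\bigcup_m\Gamma_m|\lesssim1/n$, and the $\tilde\Gamma_m$ have bounded overlap. Hence
$$\|\tilde g\|_{L^p}\lesssim\|\tilde F\|_{L^p}\lesssim\|F\|_{L^p}\lesssim n^{-(\frac1p-\frac12)}\|g\|_{L^2}.$$

In both cases, letting $n\to\infty$ gives $\tilde g=0$. This proves the Claim.

Now fix $c\in\mathbb R$ and compact sets $C_1\subset\Omega\cap\{\kappa<c\}$ and $C_2\subset\Omega\cap\{\kappa>c\}$. Cover $C_1\times C_2$ by products $U\times\tilde U$ from the Claim. Partition $C_1$ and $C_2$ into finitely many Borel pieces, so small that each product of two pieces lies in one member of the cover. Summing over the pieces gives $1_{C_2}(D)S1_{C_1}(D)=0$. The same holds with $C_1$ and $C_2$ interchanged.

Exhausting both open sets by compact sets, we find that $S$ commutes with $1_{\{\kappa<c\}}(D)$ for every $c$. This proves part 1.

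### 5.2 The scattering operator is trivial

We have $\partial_j\omega=\sin k_j$ and $\partial_j\kappa=(1+\sec^2k_j)\sin k_j$. Therefore
$$\partial_1\omega\,\partial_2\kappa-\partial_2\omega\,\partial_1\kappa=\sin k_1\sin k_2\,(\sec^2k_2-\sec^2k_1).$$
So $\nabla\omega$ and $\nabla\kappa$ are linearly independent on an open set $\Omega_1\subset\Omega$ of full measure. This is where $d\ge2$ is essential. For $d=1$, $\kappa$ is a function of $\omega$, and the conservation law says nothing new.

**The case $V\in\ell^1$.** By the coarea formula, $\Omega_1$ has full surface measure in $M_E$ for almost every $E$. On $M_E\cap\Omega_1$ the restriction of $\kappa$ has no critical points, so its level sets are null. Thus the operator $B_E$ of multiplication by $\arctan\kappa$ on $L^2(M_E,d\sigma/|\nabla\omega|)$ has no eigenvectors.

By part 1, $S(E)$ commutes with $B_E$ for almost every $E$. So does $(S(E)-I)^*(S(E)-I)$, which is compact by (F1). If this operator were nonzero, it would have a nonzero finite-dimensional eigenspace. That space would be invariant under $B_E$, and so would contain an eigenvector of $B_E$. Hence $S(E)=I$ almost everywhere.

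**The case $|V(x)|\lesssim(1+|x|)^{-1-\varepsilon}$.** Let $\hat f\in C_c^\infty(\Omega_1)$ and $f_s=e^{-is\kappa(D)}f$. By part 1 and Cook's formula,
$$\|(S-I)f\|_2=\|(S-I)f_s\|_2\le\|(W_--W_+)f_s\|_2\le\int_{\mathbb R}\|Ve^{-itH_0}f_s\|_2\,dt .$$
On the support of $\hat f$ we have $|t\nabla\omega+s\nabla\kappa|\ge2c(|s|+|t|)$ for some $c>0$. Integration by parts then gives
$$|(e^{-itH_0}f_s)(x)|\le C_N(1+|s|+|t|)^{-N}\qquad\text{for }|x|\le c(|s|+|t|).$$
For the remaining $x$ we use the decay of $V$. The integrand is thus $O((1+|s|+|t|)^{-1-\varepsilon})$. Letting $s\to\infty$ gives $Sf=f$, and such $f$ are dense. ∎

## 6. Proof of Theorem 1

We have $W_+f=\overline{W_-\bar f}$. By this identity and duality, it suffices to treat $W_-$. In view of (F1) and Theorem 2, it remains to prove the following.

**Proposition 9.** *If $d\ge2$, $V\in\ell^1$ is real, and $S=I$, then $V=0$.*

For $d=2$ we need a determinant inequality.

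**Lemma 10.** *Let $A=X+Y$ with $X,Y$ trace class, and let $P$ be an orthogonal projection with $\dim\ker P=r<\infty$. Then*
$$|\det(I+A)|\le(1+\|A\|)^r\exp\Bigl(|\operatorname{tr}X|+r\|X\|+\tfrac12\|X\|_{\rm HS}^2+\|YP\|_{\rm tr}\Bigr).$$

*Proof.* Choose an orthonormal basis $e_1,\dots,e_r$ of $\ker P$. Complete it by an orthonormal basis of $\operatorname{Ran}P$ consisting of eigenvectors of $|YP|$. Then $\sum_{i>r}\|Ye_i\|=\|YP\|_{\rm tr}$. For $i>r$,
$$\|(I+A)e_i\|\le\tfrac12\bigl(1+\|(I+X)e_i\|^2\bigr)+\|Ye_i\|\le\exp\Bigl(\operatorname{Re}\langle Xe_i,e_i\rangle+\tfrac12\|Xe_i\|^2+\|Ye_i\|\Bigr).$$
For $i\le r$ use $\|(I+A)e_i\|\le1+\|A\|$. Apply Hadamard's determinant inequality to the finite sections of $I+A$ and pass to the limit. ∎

*Proof of Proposition 9.* It suffices to show that $\Phi\equiv1$. Indeed, $H_0$ has zero diagonal, so $\operatorname{tr}(VH_0)=0$ and
$$\log\Phi(z)=-\frac1z\sum_xV(x)-\frac1{2z^2}\sum_xV(x)^2+O(|z|^{-3})\qquad(z\to\infty).$$
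Thus $\Phi\equiv1$ forces $\sum_x V(x)^2=0$.

By (F1), $\Phi(E+i0)=\Phi(E-i0)$ for almost every $E$. If $d\ge3$, the continuity established in Section 2 and Morera's theorem show that $\Phi$ is entire. It tends to $1$ at infinity, so $\Phi\equiv1$.

Now let $d=2$. The same argument shows that $\Phi$ is holomorphic on $\mathbb C\setminus\{-2,0,2\}$. We must remove the three singularities.

Let $P$ be multiplication by the indicator of the complement of a finite set. Writing $m(D)$ as an integral of rank-one kernels gives
$$\|u\,m(D)\,wP\|_{\rm tr}\le(2\pi)^{-2}\|m\|_{L^1(\mathbb T^2)}\|u\|_2\|Pw\|_2 . \tag{8}$$
We can make $\|Pw\|_2$ as small as we wish by enlarging the finite set.

*The points $\pm2$.* These are the values of $\omega$ at its two nondegenerate extrema, so the density of states is bounded near them. Hence, for nonreal $z$ near $\pm2$,
$$\|(\omega-z)^{-1}\|_{L^1}\lesssim\log(1/|\operatorname{Im}z|).$$
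By (3) and Lemma 5(1), $\|A(z)\|$ obeys the same bound. Apply Lemma 10 with $X=0$, and use (8) with $\|Pw\|_2$ sufficiently small. This gives
$$|\Phi(z)|\lesssim|\operatorname{Im}z|^{-1/2}.$$
Integrating over a circle of radius $\varrho$, the Laurent coefficient of index $-j$ is $O(\varrho^{j-1/2})$. It therefore vanishes for every $j\ge1$, and both singularities are removable.

*The point $0$.* By (3), (F2) and Lemma 5(1), we have $|\Phi(z)|\le\exp(C\log^2(1/|z|))$ near $0$. Thus $\zeta\mapsto\Phi(1/\zeta)$ is entire of order zero, equals $1$ at the origin, and has only real zeros. By Hadamard's factorisation theorem,
$$\Phi(z)=\prod_j(1-\lambda_j/z)$$
with real $\lambda_j\ne0$. Unless the product is empty, it follows that
$$|\Phi(iy)|\ge|\lambda_1|/y\qquad(y>0). \tag{9}$$

On the other hand, write $A(iy)=X+Y$ with
$$X=u\,\frac{H_0}{H_0^2+y^2}\,w,\qquad Y=u\,\frac{iy}{H_0^2+y^2}\,w .$$
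The middle factor of $X$ has kernel $\operatorname{Re}G_{iy}$. By Lemma 5(2), $\|X\|_{\rm HS}$ and $|\operatorname{tr}X|$ are bounded uniformly in $y$. By Lemma 5(1), for small $y$,
$$(2\pi)^{-2}\Bigl\|\frac y{\omega^2+y^2}\Bigr\|_{L^1}=\operatorname{Im}G_{iy}(0)\lesssim\log\frac1y,\qquad\|A(iy)\|\lesssim\log\frac1y .$$
Lemma 10 and (8), with $\|Pw\|_2$ small, now give $|\Phi(iy)|\lesssim y^{-1/2}$. This contradicts (9) as $y\to0$. So the product is empty and $\Phi\equiv1$. ∎

This completes the proof of Theorem 1.

## 7. Proof of Theorem 3

Put $\sigma=d/3$. Let $\mathcal A$ be the class of scalar-, vector- or operator-valued functions $F\in L^1(\mathbb R)$ with
$$[F]:=\operatorname*{ess\,sup}_t\,(1+|t|)^\sigma\|F(t)\|<\infty,$$
normed by $\|F\|_{L^1}+[F]$. If $t=t_1+\dots+t_n$, then $|t_i|\ge|t|/n$ for some $i$. Hence
$$[F_1*\dots*F_n]\le n^\sigma\sum_i[F_i]\prod_{j\ne i}\|F_j\|_{L^1}. \tag{10}$$
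In this section write $\hat F(\lambda)=\int e^{i\lambda t}F(t)\,dt$, and let $\hat{\mathcal A}$ be the class of transforms of elements of $\mathcal A$. It contains $C_c^\infty(\mathbb R)$, and by (10) it is closed under products.

By Lemma 4 and the bound $|K(t,x)|\lesssim(1+|t|)^{-\sigma}$, the function
$$a(t)=i1_{\{t>0\}}\,ue^{-itH_0}w$$
belongs to $\mathcal A$, and $\hat a(\lambda)=A(\lambda+i0)$. For the same reasons, the functions
$$G_{\lambda+i0}(x),\qquad uR_0(\lambda+i0)\delta_x,\qquad wR_0(\lambda+i0)\delta_x \tag{11}$$
are bounded in $\hat{\mathcal A}$, uniformly in $x$.

By continuity, $I+\hat a$ is invertible on an open interval $\Lambda\supset[-d,d]$. We claim that
$$\chi\,(I+\hat a)^{-1}\in\hat{\mathcal A}\qquad\text{for every }\chi\in C_c^\infty(\Lambda). \tag{12}$$
Fix $\lambda_0\in\Lambda$ and a Schwartz function $\varphi$ with $\hat\varphi=1$ near $0$. Put
$$\varphi_\delta(t)=\delta\varphi(\delta t)e^{-i\lambda_0t},\qquad B=(I+\hat a(\lambda_0))^{-1},\qquad r=B\bigl(\varphi_\delta\,\hat a(\lambda_0)-\varphi_\delta*a\bigr)\in\mathcal A .$$
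By dominated convergence,
$$\|r\|_{L^1}\le\|B\|\int\|a(s)\|\,\|\varphi-\varphi(\cdot-\delta s)\|_{L^1}\,ds\longrightarrow0\qquad(\delta\to0).$$
Fix $\delta$ with $\|r\|_{L^1}\le1/2$. By (10), the series $\sum_{n\ge1}r^{*n}$ converges in $\mathcal A$. Near $\lambda_0$ we have $I-\hat r=B(I+\hat a)$, and therefore
$$(I+\hat a)^{-1}=B+\sum_{n\ge1}\hat r^{\,n}B .$$
A partition of unity now gives (12).

The resolvent $R(z)=(H-z)^{-1}$ satisfies
$$R(z)=R_0(z)-R_0(z)\,w\,(I+A(z))^{-1}\,u\,R_0(z).$$
Its matrix elements therefore extend continuously to $\Lambda$ from above, so the spectrum of $H$ in $\Lambda$ is purely absolutely continuous. Outside $[-d,d]$ the spectrum is discrete. Thus $\chi(H)=P_{ac}(H)$ for any real $\chi\in C_c^\infty(\Lambda)$ that equals $1$ on $[-d,d]$.

By (11), (12) and the resolvent formula,
$$\chi(\lambda)R(\lambda+i0)(x,y)=\hat F_{xy}(\lambda),\qquad\sup_{x,y}\,[F_{xy}]<\infty .$$
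Since $H$ has real matrix elements, Stone's formula and Fourier inversion give
$$\bigl(e^{-itH}P_{ac}(H)\bigr)(x,y)=\frac1\pi\int e^{-it\lambda}\operatorname{Im}\hat F_{xy}(\lambda)\,d\lambda=\frac1i\Bigl(F_{xy}(t)-\overline{F_{xy}(-t)}\Bigr).$$
This is $O((1+|t|)^{-d/3})$ uniformly in $x$ and $y$. ∎
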